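\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\G}{\Gamma}
\newcommand{\tG}{\widetilde{\Gamma}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Zb}{\overline{\mathbb{Z}}}
\newcommand{\ep}{\varepsilon}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sV}{\mathsf{V}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
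\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\fr}{fr}

\title{Central extensions and rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For an irreducible lattice $\G$ in a semisimple Lie group $G$ of Hermitian type and real rank at least two, we prove that the preimage of $\G$ in the universal cover of $G$ is not residually finite. In fact, all its finite-index subgroups contain one fixed finite-index subgroup of $\pi_1(G)$. Deligne derived this phenomenon in 1978 from the congruence subgroup property, which is open for many cocompact lattices and is not used here. We express the class of the central extension through determinant line bundles and pair it with rational curves on the reductions modulo $p$ of a unitary Shimura variety. As an application, we show that every such lattice is Ulam stable.
\end{abstract}
\maketitle

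\section{Introduction}

Central extensions of arithmetic groups can fail to be residually finite. Deligne \cite{Deligne} showed that, for $g\geq2$, every finite-index subgroup of the preimage of $Sp_{2g}(\Z)$ in the universal cover of $Sp_{2g}(\R)$ contains $2\pi_1(Sp_{2g}(\R))$. Raghunathan \cite{Rag84} gave cocompact examples in covers of $Spin(2,n)$. Combined with the finiteness of the metaplectic kernel \cite{PrR}, Deligne's argument applies to arithmetic groups with the congruence subgroup property. Serre's conjecture therefore predicts the same behavior for all irreducible lattices of higher rank. That conjecture is open for many anisotropic groups defined by division algebras, see \cite{Rapinchuk}. Rank one is different: Stover and Toledo \cite{ST} and Hill \cite{Hill} found lattices in $SU(2,1)$ with residually finite preimage.

The same extensions are a source of almost representations. Kazhdan \cite{Kazhdan} used a central extension to show that surface groups are not Ulam stable. Burger, Ozawa and Thom \cite{BOT} proved that $SL_n(\Z)$, $n\geq3$, is Ulam stable. Glebsky, Lubotzky, Monod and Rangarajan \cite{GLMR} extended this to lattices in many groups of higher rank, under a hypothesis that excludes every group of Hermitian type.

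In this paper we remove the congruence subgroup property from Deligne's theorem for groups of Hermitian type, and we deduce Ulam stability for their lattices.

Specifically, let $G$ be a connected semisimple Lie group with finite center and no compact factors, whose symmetric space $D$ is Hermitian. The group $Z=\pi_1(G)$ is infinite. For a lattice $\G\subset G$, its preimage in the universal cover $\widetilde G$ is a central extension
\begin{equation}\label{eq:ext}
0\longrightarrow Z\longrightarrow\tG\longrightarrow\G\longrightarrow1,
\end{equation}
given by a 2-cocycle $\sigma\in Z^2(\G,Z)$.

\begin{theorem}\label{thm:main}
Suppose that $G$ has real rank at least two and that $\G$ is irreducible. Then there is $m\geq1$ such that every finite-index subgroup of $\tG$ contains $mZ$. In particular, $\tG$ is not residually finite.
\end{theorem}

The theorem covers, for instance, the cocompact lattices in $SU(a,b)$, $a,b\geq2$, that come from division algebras of degree $a+b$. To our knowledge no case of these was known when $a+b$ is prime. It has the following consequences.

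\begin{corollary}\label{cor:main}
Let $G$ and $\G$ be as in Theorem~\ref{thm:main}.
\begin{itemize}
\item[(1)] The twisted group $C^*$-algebra $C^*(\G,\chi\circ\sigma)$ has a nonzero finite-dimensional representation for only finitely many characters $\chi$ of $Z$.
\item[(2)] If $\G$ is torsion-free, there is $m_0$ such that the canonical class of a finite cover of $\G\backslash D$ is never divisible in integral cohomology by an integer greater than $m_0$.
\item[(3)] The preimage of $\G$ in some finite cover of $G$ is neither residually finite nor virtually torsion-free.
\end{itemize}
\end{corollary}

Dadarlat and Glebe \cite[Theorem 1.2]{DG} showed that a nonzero class in $H^2(\G,\R)$ with a bounded representative obstructs stability with respect to tracial $C^*$-algebras. The K\"ahler class of a cocompact lattice is such a class. For matrices we obtain the opposite conclusion.

\begin{theorem}\label{thm:ulam}
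Let $G$ and $\G$ be as in Theorem~\ref{thm:main}. There are $\ep_0,C>0$ with the following property. For every $d\geq1$ and every unital map $\rho:\G\to U(d)$ with
\[
\sup_{s,t\in\G}\|\rho(s)\rho(t)-\rho(st)\|\leq\ep\leq\ep_0,
\]
there is a homomorphism $\pi:\G\to U(d)$ with $\sup_{s\in\G}\|\rho(s)-\pi(s)\|\leq C\ep$.
\end{theorem}

Our argument resembles the method of \cite{DG}, where a determinant turns the defect of an almost representation into the class of a central extension, and pairing that class with 2-cycles gives numbers subject to an integrality condition. For a homomorphism $\theta:Z\to\R$ and a $d$-dimensional projective representation with multiplier $e^{2\pi i\theta\circ\sigma}$, the condition reads
\[
d\,\langle\theta\circ\sigma,c\rangle\in\Z,\qquad c\in H_2(\G,\Z).
\]
It says little when $d$ is large. The factor $d$ could be dropped if $c$ were carried by a sphere, since spheres lift to all covers. The space $\G\backslash D$ is aspherical, but its reductions modulo primes contain rational curves, and we use these as 2-cycles.

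For $Sp_{2g}(\Z)$ the argument is short. Moret-Bailly \cite{MB} constructed a family of abelian surfaces over $\PP^1$ in characteristic $p$ whose Hodge bundle has degree $p-1$. If the determinant of the Hodge bundle has an $m$-th root on a finite \'etale cover of the moduli space, then $m$ divides $p-1$ for all large $p$. Thus $m\leq2$, which is Deligne's bound. We adapt Moret-Bailly's construction to all unitary groups of higher rank. For Hilbert modular surfaces, curves of this kind appear in \cite{BG}.

We do not prove the congruence subgroup property for any lattice. Nor do we treat groups having both Hermitian and non-Hermitian noncompact factors.

Section~\ref{sec:2} collects facts on arithmetic groups and their extensions. The rational curves are constructed in Section~\ref{sec:3}. We prove Theorem~\ref{thm:main} for unitary groups in Section~\ref{sec:4} and for the remaining types in Section~\ref{sec:5}. Section~\ref{sec:6} contains the proof of Theorem~\ref{thm:ulam}.

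\section{Preliminaries}\label{sec:2}

For a group $\Delta$, let $\fr(\Delta)$ be the intersection of its finite-index subgroups. It is unchanged when $\Delta$ is replaced by a finite-index subgroup. Any homomorphism $\Delta\to\Delta'$ maps $\fr(\Delta)$ into $\fr(\Delta')$.

\begin{definition}
Let $F$ be a totally real number field. A \emph{Hermitian $F$-group} is a simply connected, absolutely almost simple $F$-group $\bG$ such that $\bG(F_v)$ is compact or of Hermitian type for each real place $v$. We write $S$ for the set of real places where it is noncompact. The \emph{rank} of $\bG$ is the real rank of the connected Lie group $G_\infty=\prod_v\bG(F_v)$.

We have $Z=\pi_1(G_\infty)\cong\Z^S$, and each arithmetic subgroup $\G\subset\bG(F)$ has an extension \eqref{eq:ext}. We say that $\bG$ has \emph{property (D)} if $\fr(\tG)$ contains $mZ$ for some $m\geq1$. This does not depend on $\G$.
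\end{definition}

By the arithmeticity theorem \cite[Chapter IX]{Margulis}, a lattice as in Theorem~\ref{thm:main} is commensurable, modulo centers and compact factors, with an arithmetic subgroup of a simply connected, absolutely almost simple group over a number field $F$. A complex simple group is neither compact nor Hermitian, so $F$ is totally real. The preimages of the two lattices in $\widetilde G$ are commensurable, and so are the two fundamental groups. Hence Theorem~\ref{thm:main} amounts to property (D) for Hermitian $F$-groups of rank at least two.

Let $K_\infty\subset G_\infty$ be a maximal compact subgroup, so that $D=G_\infty/K_\infty$ and $\pi_1(K_\infty)=Z$. A character $\chi$ of $K_\infty$ induces a map $\chi_*:Z\to\Z$. For torsion-free $\G$ it also defines a line bundle $\mathcal L_\chi$ on $\G\backslash D$. The fundamental group of the corresponding circle bundle is the push-out of \eqref{eq:ext} along $\chi_*$. Thus, up to a sign convention,
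\begin{equation}\label{eq:chern}
c_1(\mathcal L_\chi)=[\chi_*\circ\sigma]\in H^2(\G,\Z)=H^2(\G\backslash D,\Z).
\end{equation}

\begin{lemma}\label{lem:vanish}
A homomorphism $\theta:Z\to\Z/m$ is trivial on $Z\cap\Delta$ for some finite-index subgroup $\Delta\subset\tG$ if and only if $[\theta\circ\sigma]$ vanishes in $H^2(\G',\Z/m)$ for some finite-index subgroup $\G'\subset\G$.
\end{lemma}
\begin{proof}
The class vanishes on $\G'$ exactly when $\theta$ extends to a homomorphism on the preimage of $\G'$. Given such an extension, take its kernel for $\Delta$. Given $\Delta$, extend $\theta$ to $Z\Delta$ by making it trivial on $\Delta$.
\end{proof}

\begin{lemma}\label{lem:transfer}
Let $\bG$ be a Hermitian $F$-group, let $\bH$ be a Hermitian $F'$-group with property (D), where $F'\supset F$, and let $\Res_{F'/F}\bH\to\bG$ be an $F$-homomorphism. Suppose that for each $v\in S$ there is $w\mid v$ such that $\pi_1(\bH(F'_w))\to\pi_1(\bG(F_v))$ is nonzero. Then $\bG$ has property (D).
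\end{lemma}
\begin{proof}
Some arithmetic subgroup of $\bH(F')$ maps into $\G$, and this map lifts to the universal covers. Hence $\fr(\tG)$ contains a nonzero element of each summand of $Z=\Z^S$.
\end{proof}

The hypothesis on $\pi_1$ holds if the image of $\bH(F'_w)$ contains the three-dimensional subgroup attached to a noncompact root $\beta$ of a compact maximal torus of $\bG(F_v)$. Indeed, the character of the maximal compact subgroup that defines the canonical bundle has nonzero degree on the loop $\beta^\vee$.

\section{Rational curves on unitary Shimura varieties}\label{sec:3}

In this section and the next, $\bG$ is a Hermitian $F$-group of type $A_{n-1}$, $n\geq2$, and of rank at least two. Then $\bG=SU(C,*)$, where $C$ is a central simple algebra of degree $n$ over a totally imaginary quadratic extension $E/F$ and $*$ is an involution of the second kind. For $n\geq3$ this follows from the classification of classical groups \cite[\S2.3]{PR}. For $n=2$, $\bG$ is the norm one group of a quaternion algebra, and we take its tensor product with any such $E$. We have
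\[
\bG(F_v)=SU(a_v,b_v),\qquad \sum_v\min(a_v,b_v)\geq2.
\]

\begin{notation}\label{not:moduli}
(The moduli space, see \cite[\S\S4, 5, 8]{Kottwitz92}.) Let $B=C^{op}$, choose a positive involution $\dagger$ on $B$, and let $V=B$ as a left $B$-module. For a suitable $\beta=-\beta^\dagger$, the alternating form $\psi(x,y)=\mathrm{Tr}_{B/\Q}(x\beta y^\dagger)$ induces the involution $*$ on $\mathrm{End}_B(V)=C$. The domain $D$ is the set of complex structures $J\in C\otimes\R$ for which $\psi(x,Jy)$ is symmetric and positive definite.

Fix a $\dagger$-stable order $\mathcal O\subset B$ containing $\mathcal O_E$, and an $\mathcal O$-lattice $\Lambda\subset V$ on which $\psi$ is integral. Each $J\in D$ gives a polarized abelian variety $A_J=(V\otimes\R,J)/\Lambda$.

Consider abelian schemes of this dimension, with a polarization of this degree, an action of $\mathcal O$ on which the Rosati involution is $\dagger$, and a full level 3 structure. For sufficiently divisible $N$, they have a quasi-projective fine moduli scheme $\mathcal M$ over $\Z[1/N]$. The $A_J$ fill out a connected component $X$ of $\mathcal M_{\Qb}$ with $X(\C)=\G_0\backslash D$. Here $\G_0$ is the torsion-free group of automorphisms of $(\Lambda,\mathcal O,\psi)$ that are trivial modulo 3. The reduced norms of its elements are roots of unity in $E$, so the arithmetic group $\G=\G_0\cap\bG(F)$ has finite index in $\G_0$.

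Let $\Zb$ be the ring of algebraic integers. After enlarging $N$, the component $X$ extends to an open and closed subscheme $\mathcal X$ of $\mathcal M_{\Zb[1/N]}$. The Lie algebra of the universal abelian scheme over $\mathcal X$ splits under $\mathcal O_E$ into summands $\Lie_\tau$, indexed by the embeddings $\tau:E\to\Qb\subset\C$. For $v\in S$ choose $\tau_v$ above $v$ and put
\[
\mathcal L_v=\det\Lie_{\tau_v}.
\]
\end{notation}

Over $D$, the bundle $\Lie_{\tau_v}$ is a sum of $n$ copies of the homogeneous bundle given by one of the two blocks of $S(U(a_v)\times U(b_v))$, or by its conjugate. The determinant of either block identifies $\pi_1(SU(a_v,b_v))$ with $\Z$. Choosing the signs in $Z\cong\Z^S$ suitably and writing $\sigma=(\sigma_v)_{v\in S}$, we obtain from \eqref{eq:chern} that
\begin{equation}\label{eq:Lv}
c_1(\mathcal L_v)=n[\sigma_v]\quad\text{on }\G\backslash D.
\end{equation}

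The curves will pass through the reductions of a single point with complex multiplication.

\begin{lemma}\label{lem:CM}
There are a CM field $L$ with $E\subset L\subset C$ and $[L:E]=n$, and a point $J_0\in D\cap(L\otimes\R)$, such that:
\begin{itemize}
\item[(1)] $*$ restricts to complex conjugation on $L$;
\item[(2)] $\Gal(\Qb/\Q)$ is transitive on the ordered pairs of distinct embeddings $L\to\Qb$ that agree on $E$;
\item[(3)] $\Lie A_{J_0}=\bigoplus_{\nu\in\Phi}\nu^{\oplus n}$ for a CM type $\Phi$ of $L$, and the number of $\nu\in\Phi$ extending a given embedding of $E$ above $v$ is $a_v$ or $b_v$.
\end{itemize}
\end{lemma}
\begin{proof}
Choose two finite places $\mathfrak q_1,\mathfrak q_2$ of $F$ that split in $E$ and at which $C$ splits. At these places the $F$-vector space $\{y\in C:y^*=y\}$ becomes a full matrix algebra. By weak approximation it contains an element $y$ whose reduced characteristic polynomial $f\in F[t]$ has the following properties:
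\begin{itemize}
\item it has distinct real roots at every real place;
\item it is irreducible over $F_{\mathfrak q_1}$;
\item it has irreducible factors of degrees $1$ and $n-1$ over $F_{\mathfrak q_2}$.
\end{itemize}
Then the Galois group of $f$ over $E$ is 2-transitive, and $L=E(y)$ is a CM field satisfying (1) and (2).

At a real place $v$, the element $y$ is self-adjoint for a Hermitian form of signature $(a_v,b_v)$. Its eigenlines are orthogonal, so $a_v$ of them are positive and $b_v$ are negative. This decomposition defines a point $J_0$ satisfying (3).
\end{proof}

Let $K\subset\Qb$ be the Galois closure of $L$. The variety $A_{J_0}$ has complex multiplication, so it defines a point of $X(\Qb)$. We enlarge $N$ so that this point extends to $\mathcal X(\Zb[1/N])$. We also arrange that each $p\nmid N$ is unramified in $K$, that $\mathcal O\otimes\Z_p$ is a product of matrix algebras over the factors of $\mathcal O_E\otimes\Z_p$, that the degree of the polarization is prime to $p$, and that $\mathcal O_L\otimes\Z_p$ preserves $\Lambda\otimes\Z_p$.

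\begin{proposition}\label{prop:curve}
For each $v\in S$ there are $u\in S$ and $\phi\in\Gal(K/\Q)$ with the following property. Let $\mathfrak P$ be a maximal ideal of $\Zb$ over a prime $p\nmid N$ whose Frobenius element in $\Gal(K/\Q)$ is $\phi$, and let $k=\Zb/\mathfrak P$. Then there is a morphism $f:\PP^1_k\to\mathcal X_k$ such that
\begin{equation}\label{eq:degree}
\deg f^*\mathcal L_w=n(\delta_{w,u}-p\,\delta_{w,v}),\qquad w\in S.
\end{equation}
\end{proposition}
\begin{proof}
\emph{Step 1: the element $\phi$.} Call $(\nu_1,\nu_0)$ a mixed pair if $\nu_1\in\Phi$ and $\nu_0\notin\Phi$ are embeddings of $L$ that agree on $E$. We choose mixed pairs $(\nu_1,\nu_0)$ over some $u\in S$ and $(\nu_1',\nu_0')$ over $v$ so that the sets
\[
I=\{\nu_1,\nu_0,\bar\nu_1,\bar\nu_0\},\qquad I'=\{\nu_1',\nu_0',\bar\nu_1',\bar\nu_0'\}
\]
are disjoint. If $S\neq\{v\}$, any $u\neq v$ will do. If $S=\{v\}$, then $a_v,b_v\geq2$, and we take two disjoint pairs above $\tau_v$. This is the only place in the section where the rank is used.

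By Lemma~\ref{lem:CM}(2) there is $\phi$ with $\phi\nu_1=\nu_0'$ and $\phi\nu_0=\nu_1'$. Let $h$ be the indicator function of $\Phi$, and put $I_1=\{\nu_1,\bar\nu_0\}$ and $I_0=\{\nu_0,\bar\nu_1\}$. Since $L$ is a CM field, $\phi$ commutes with conjugation of its embeddings. Therefore
\begin{equation}\label{eq:h}
h=1\text{ on }I_1\cup\phi I_0,\qquad h=0\text{ on }I_0\cup\phi I_1,\qquad \phi I\cap I=\emptyset.
\end{equation}

\emph{Step 2: two lattices.} Let $A$ be the reduction of $A_{J_0}$ modulo $\mathfrak P$, and let $M$ be its contravariant Dieudonn\'e module over the Witt ring $W=W(k)$, with operators $\sF$ and $\sV$. We use the convention of \cite{Fontaine}, in which $M/\sF M$ is the cotangent space, both for $p$-divisible groups and for finite groups.

Through $\mathfrak P$ we identify embeddings of $L$ with homomorphisms $\mathcal O_L\to W$. The Frobenius of $W$ then acts on them by $\nu\mapsto\phi\nu$. Since $\dim_LV=n$, we have $M=\bigoplus_\nu M_\nu$ with each $M_\nu$ of rank $n$. The ring $\mathcal O\otimes W$ acts on $M_\nu$ through a factor $M_n(W)$, so $M_\nu/pM_\nu$ is a simple module.

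It follows that $\sF M_{\phi^{-1}\nu}$ is either $M_\nu$ or $pM_\nu$. The second case occurs exactly when $\nu$ appears in the cotangent space, that is, when $\nu\in\Phi$. As $\sF\sV=p$, we get
\begin{equation}\label{eq:FV}
\sF M_\nu=p^{h(\phi\nu)}M_{\phi\nu},\qquad \sV M_\nu=p^{1-h(\nu)}M_{\phi^{-1}\nu}.
\end{equation}
The polarization gives a perfect alternating form $\langle\,,\rangle$ on $M$, which pairs $M_\nu$ with $M_{\bar\nu}$. Define
\[
M^+=\bigoplus_{\nu\in I_0}p^{-1}M_\nu\oplus\bigoplus_{\nu\notin I_0}M_\nu,\qquad
M^-=\bigoplus_{\nu\in I_1}pM_\nu\oplus\bigoplus_{\nu\notin I_1}M_\nu.
\]
These lattices are $\mathcal O$-stable and dual to each other. We claim that
\begin{equation}\label{eq:kill}
\sF M^+\subset M^-,\qquad\sV M^+\subset M^-.
\end{equation}
If $\nu\in I_0$, then \eqref{eq:h} and \eqref{eq:FV} give $\sF(p^{-1}M_\nu)=M_{\phi\nu}$ and $\sV(p^{-1}M_\nu)=M_{\phi^{-1}\nu}$. Both lie in $M^-$, because $\phi^{\pm1}\nu\notin I$. If $\nu\notin I_0$, there is something to check only when $\phi\nu\in I_1$ or $\phi^{-1}\nu\in I_1$. In the first case $h(\phi\nu)=1$, and in the second $h(\nu)=0$. In both, \eqref{eq:FV} supplies the required factor $p$. This proves \eqref{eq:kill}.

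Let $\tau=\nu_1|_E$. Then $Q=M^+/M^-$ splits as $Q_\tau\oplus Q_{\bar\tau}$. Each summand is a sum of two copies of a simple $\mathcal O\otimes k$-module of dimension $n$, and $p\langle\,,\rangle$ puts the two summands in perfect duality.

The simple submodules $P\subset Q_\tau$ are the $k$-points of a projective line. For each of them let $M_P$ be the preimage of $P\oplus P^\perp$ in $M^+$. It is self-dual and $\mathcal O$-stable, and it is a Dieudonn\'e module by \eqref{eq:kill}. For $P=M_{\nu_1}/pM_{\nu_1}$ we recover $M$.

\emph{Step 3: the family.} The inclusions $M^-\subset M\subset M^+$ correspond to $\mathcal O$-linear isogenies $A^+\to A\to A^-$ of $p$-power degree. The kernel $H$ of $A^+\to A^-$ has Dieudonn\'e module $Q$, on which $\sF=\sV=0$. Hence $H\cong\alpha_p^{4n}$ is the Frobenius kernel of the vector group $\Lie H=Q^\vee$.

The annihilators of the spaces $P\oplus P^\perp$ form an $\mathcal O$-stable subbundle of the trivial bundle with fiber $Q^\vee$, namely
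\[
\mathcal U=\mathcal U_\tau\oplus\mathcal U_{\bar\tau},\qquad \mathcal U_\tau\cong\mathcal U_{\bar\tau}\cong\mathcal O_{\PP^1}(-1)^{\oplus n}.
\]
Let $\mathcal H$ be the kernel of the relative Frobenius $\mathcal U\to\mathcal U^{(p)}$. It is a finite flat subgroup of $H\times\PP^1$. Put
\[
\mathcal A=(A^+\times\PP^1)/\mathcal H.
\]
This is an abelian scheme with an action of $\mathcal O$, and its fiber at $P$ has Dieudonn\'e module $M_P$.

We transport the level structure and the polarization of $A$ along $A\leftarrow A^+\to\mathcal A$. The polarization becomes a quasi-isogeny $\mathcal A\to\mathcal A^\vee$, integral away from $p$. Since $M_P$ is self-dual, on every closed fiber it is an isogeny of the original degree. The locus where a quasi-isogeny is an isogeny is a closed subscheme \cite[Proposition 2.9]{RZ}, and $\PP^1$ is reduced. So we have a polarization of $\mathcal A$, and hence a morphism $f:\PP^1_k\to\mathcal M_k$. Its image is connected and contains the point $A$, so it lies in $\mathcal X_k$.

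\emph{Step 4: the degrees.} Embed $\mathcal H$ diagonally in $A^+\times\mathcal U$. The quotient is a smooth group scheme over $\PP^1$ with an action of $\mathcal O$. It is an extension of $\mathcal A$ by $\mathcal U$, and also of $\mathcal U^{(p)}$ by $A^+\times\PP^1$. We compare the two resulting exact sequences of Lie algebras. The bundle $\Lie(A^+\times\PP^1)$ is trivial, so for each embedding $\kappa$ of $E$,
\[
\deg\Lie_\kappa\mathcal A=\deg(\mathcal U^{(p)})_\kappa-\deg\mathcal U_\kappa.
\]
Now $\mathcal U$ has two components of degree $-n$, of types $\tau$ and $\bar\tau$, and these embeddings lie above $u$. Its Frobenius pullback has two components of degree $-pn$, of types $\phi\tau$ and $\phi\bar\tau$, which lie above $v$. This gives \eqref{eq:degree}.
\end{proof}

\section{Non-residual finiteness for unitary groups}\label{sec:4}

We keep the notation of Section~\ref{sec:3}. Let $r$ be the number of roots of unity in $K$.

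\begin{theorem}\label{thm:A}
Every finite-index subgroup of $\tG$ contains $nrZ$. Thus every Hermitian $F$-group of type $A$ and rank at least two has property (D).
\end{theorem}
\begin{proof}
Let $\Delta\subset\tG$ have finite index. It suffices to show that $nr\theta=0$ for each homomorphism $\theta:Z\to\Z/m$ that is trivial on $Z\cap\Delta$. Write $\theta(z)=\sum_{w\in S}t_wz_w$ with $t_w\in\Z$, and put
\[
\mathcal L=\bigotimes_{w\in S}\mathcal L_w^{\,t_w}.
\]
By Lemma~\ref{lem:vanish} and \eqref{eq:Lv}, the class $c_1(\mathcal L)$ vanishes modulo $m$ on $\G'\backslash D$ for some finite-index subgroup $\G'\subset\G$.

By the Riemann existence theorem, $\G'\backslash D=Y(\C)$ for a finite \'etale cover $Y\to X$ over $\Qb$. The Kummer sequence and the comparison theorem give an injection
\[
\mathrm{Pic}(Y)/m\hookrightarrow H^2_{\text{\'et}}(Y,\mu_m)\cong H^2(Y(\C),\Z/m),
\]
induced by $c_1$. Hence $\mathcal L$ has an $m$-th root on $Y$. For some multiple $N'$ of $N$, the cover extends to a finite \'etale cover $\mathcal Y\to\mathcal X_{\Zb[1/N']}$ on which $\mathcal L$ still has an $m$-th root.

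Fix $v\in S$, and let $u$ and $\phi$ be given by Proposition~\ref{prop:curve}. Let $\mathcal P$ be the set of primes $p\nmid N'$ that have $\phi$ as a Frobenius element. For $p\in\mathcal P$, the curve $f:\PP^1_k\to\mathcal X_k$ lifts to $\mathcal Y_k$, because $\PP^1_k$ has no nontrivial connected finite \'etale cover. So $m$ divides $\deg f^*\mathcal L$, and \eqref{eq:degree} yields
\begin{equation}\label{eq:pairing}
n(t_u-p\,t_v)\equiv0\pmod m,\qquad p\in\mathcal P.
\end{equation}

Let $m'$ be the order of $nt_v$ in $\Z/m$. By \eqref{eq:pairing}, all primes in $\mathcal P$ are congruent modulo $m'$. Suppose that a primitive $m'$-th root of unity $\zeta$ is not in $K$. Then $\phi$ has two extensions to $K(\zeta)$ that differ on $\zeta$. Chebotarev's theorem gives primes in $\mathcal P$ having each of them as a Frobenius element, and these primes are not congruent modulo $m'$. Therefore $\zeta\in K$, so that $m'$ divides $r$. Thus $nrt_v\equiv0\pmod m$ for every $v\in S$.
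\end{proof}

\section{Non-residual finiteness for groups of Hermitian type}\label{sec:5}

We reduce the other types to Theorem~\ref{thm:A} by finding suitable subgroups. Let $\bG$ be a Hermitian $F$-group with absolute root system $\Sigma$ and Weyl group $W$. Its $*$-action is a homomorphism $\Gal(\Qb/F)\to\Aut(\Sigma)/W$.

A \emph{grading} is a homomorphism $\Z\Sigma\to\{\pm1\}$. The first Galois cohomology set of the compact adjoint real group is the set of $W$-orbits of gradings \cite[III.4.5]{Serre}. Here the roots of sign $-1$ are the noncompact roots of a compact maximal torus in the twisted group. Thus each real place $v$ determines an orbit $\mathfrak o_v$ of gradings, which is trivial for $v\notin S$. For $v\in S$ it contains the grading by the parity of the coefficient of a simple root that has coefficient one in the highest root.

\begin{lemma}\label{lem:sub}
Let $\varphi:\Gal(\Qb/F)\to\Aut(\Sigma)$ be a continuous homomorphism that lifts the $*$-action and sends every complex conjugation to $-1$. Let $\Psi\subset\Sigma$ be a $\varphi$-stable closed subsystem of full rank, and choose $g_v\in\mathfrak o_v$ for each real place $v$.

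Then $\bG$ has a semisimple $F$-subgroup with root system $\Psi$, whose simple factors are permuted according to $\varphi$. At each real place $v$, this subgroup contains a compact maximal torus of $\bG(F_v)$ with grading $g_v$.
\end{lemma}
\begin{proof}
Let $\bG_0$ be the quasi-split inner form of the adjoint group of $\bG$, and let $\xi\in H^1(F,\bG_0)$ be the class of $\bG$. By a theorem of Gille and Raghunathan \cite{Gille,Rag04}, every lift of the $*$-action is the Galois action on the roots of some maximal $F$-torus of a quasi-split group. Let $\mathbf T\subset\bG_0$ be such a torus for $\varphi$. It is compact at all real places. Let $\bH_0\supset\mathbf T$ be the semisimple $F$-subgroup with roots $\Psi$. We shall lift $\xi$ to $H^1(F,\bH_0)$.

We use the following facts about a semisimple group $\bH$ with algebraic fundamental group $\pi(\bH)$, from \cite[Theorem 1.2, Proposition 2.6]{Kottwitz86} and \cite{Borovoi}. There are functorial maps from $H^1(F_v,\bH)$ to the coinvariants of $\pi(\bH)$ under the local Galois group, and they are bijective for finite $v$. A family of local classes, almost all trivial, comes from $H^1(F,\bH)$ if and only if its sum in the coinvariants under $\Gal(\Qb/F)$ is zero.

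For real $v$, the group $H^1(F_v,\mathbf T)$ is the group of gradings, and twisting by one of its elements multiplies the grading of $\mathbf T$ by that element. So $\xi_v$ is the image of a class in $H^1(F_v,\mathbf T)$ whose twist has grading $g_v$. Let $\eta_v$ be the image of this class in $H^1(F_v,\bH_0)$.

The map $\pi(\bH_0)\to\pi(\bG_0)$ is onto, since the two groups share a maximal torus. So for finite $v$ we can lift $\xi_v$ to a class $\eta_v\in H^1(F_v,\bH_0)$, trivial when $\xi_v$ is trivial.

The sum of the $\eta_v$ maps to zero in the coinvariants of $\pi(\bG_0)$. Since taking coinvariants is right exact, this sum is represented by some $x\in\ker(\pi(\bH_0)\to\pi(\bG_0))$. Choose a finite place at which $\mathbf T$ splits and $\xi$ is trivial, and replace the local class there by $-x$. The new family still lifts $(\xi_v)$ and has sum zero, so it comes from some $\eta\in H^1(F,\bH_0)$.

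By the Hasse principle for adjoint groups \cite[Theorem 6.22]{PR}, $\eta$ maps to $\xi$. Twist $\bH_0\subset\bG_0$ by $\eta$ and take the identity component of the preimage in $\bG$.
\end{proof}

The following is Theorem~\ref{thm:main} in the form explained in Section~\ref{sec:2}.

\begin{theorem}\label{thm:all}
Every Hermitian $F$-group of rank at least two has property (D).
\end{theorem}
\begin{proof}
Type $A$ is Theorem~\ref{thm:A}. The other possible types are $B_n$ and $C_n$ with $n\geq2$, $D_n$ with $n\geq4$, $E_6$ and $E_7$. We postpone $D_n$ for $n\geq5$.

In the remaining cases we apply Lemma~\ref{lem:sub} with $\varphi=\chi\varphi_0$. Here $\chi$ is the character of a totally imaginary quadratic extension of $F$, with values in $\{\pm1\}\subset\Aut(\Sigma)$, and $\varphi_0$ is trivial on complex conjugations. For $E_6$ we have $\Aut(\Sigma)=W\times\{\pm1\}$, and we take $\chi$ to be the $*$-action. It is nontrivial at each real place, because $\bG(F_v)$ is an inner form of the compact group. In the other cases $-1\in W$, the $*$-action is trivial on complex conjugations, and $\chi$ is arbitrary.

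We use Bourbaki's numbering, with $\alpha_0$ the lowest root. For $v\in S$ we take for $g_v$ the grading by a simple root described above.

\emph{Type $B_n$.} Let $\Psi=\{\pm e_1\pm e_2\}\cup B_{n-2}$. Let $\varphi_0$ be the character of a totally real quadratic extension, acting by $e_2\mapsto-e_2$. It exchanges the two components spanned by $e_1+e_2$ and $e_1-e_2$. Both are noncompact for the grading by $\alpha_1$.

\emph{Type $C_n$.} Let $\Psi=\{\pm2e_1,\pm2e_2\}\cup C_{n-2}$, and let such a character act by exchanging $e_1$ and $e_2$. Both $2e_1$ and $2e_2$ are noncompact for the grading by $\alpha_n$.

\emph{Type $E_6$.} Let $\varphi_0=1$, and obtain $\Psi$ by deleting $\alpha_5$ from the extended diagram. The two Hermitian gradings are conjugate under $W$, and we use the one given by $\alpha_1$. In the component $\alpha_1,\alpha_3,\alpha_4,\alpha_2,\alpha_0$ of type $A_5$, exactly the two end nodes are noncompact. Its real form is $SU(2,4)$.

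\emph{Type $E_7$.} Let $\varphi_0=1$ and delete $\alpha_2$. For the grading by $\alpha_7$, the resulting $A_7$ has real form $SU(2,6)$.

\emph{Type $D_4$.} Let $\Psi=\{\pm\alpha_0,\pm\alpha_1,\pm\alpha_3,\pm\alpha_4\}$. Each of the three Hermitian gradings makes two of its four components noncompact. The automorphisms of the extended diagram form a subgroup $V_4\rtimes S_3\subset\Aut(\Sigma)$, where the Klein group $V_4\subset W$ is transitive on the components.

Let $F_1/F$ be the totally real extension cut out by the $*$-action, with group $\Pi\subset S_3$. Choose two totally positive elements of $F_1$ whose conjugates are independent modulo squares, and adjoin the square roots of all these conjugates. This gives a totally real extension of $F$ with group $\mathbb F_2[\Pi]^2\rtimes\Pi$, which maps onto $V_4\rtimes\Pi$. We take the resulting homomorphism for $\varphi_0$. It is transitive on the four components.

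In each case we have found a Galois orbit of components of type $A$. It gives a homomorphism $\Res_{F'/F}\bH\to\bG$, where $\bH$ is simply connected of type $A$. The field $F'$ is totally real, since $-1$ fixes each component. The real forms of $\bH$ have compact maximal tori, so they are special unitary groups. Above each $v\in S$ their real ranks add up to two, and they contain a noncompact root of $\bG(F_v)$. Theorem~\ref{thm:A} and Lemma~\ref{lem:transfer} now apply.

\emph{Type $D_n$, $n\geq5$.} Here $\bG$ is the spin group of a skew-Hermitian form of rank $n$ over a quaternion algebra, possibly split. Its real forms are of type $SO(2n)$, $SO(2n-2,2)$ or $SO^*(2n)$. By weak approximation there is a nondegenerate free submodule of rank 4 whose real forms are $SO(8)$, $SO(6,2)$ and $SO^*(8)$, respectively. Its spin group is a Hermitian $F$-group of type $D_4$, and it contains a noncompact root subgroup at each $v\in S$. The previous case and Lemma~\ref{lem:transfer} complete the proof.
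\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let $m$ be as in Theorem~\ref{thm:main}.

(1) The group $\tG$ is finitely generated, so its finite-dimensional linear images are residually finite by Malcev's theorem. Hence
\begin{equation}\label{eq:malcev}
\text{every finite-dimensional representation of $\tG$ is trivial on $mZ$.}
\end{equation}
A representation of $C^*(\G,\chi\circ\sigma)$ is a unitary representation of $\tG$ in which $Z$ acts by $\chi$. So $\chi$ factors through the finite group $Z/mZ$.

(2) As in \eqref{eq:chern}, the canonical class is $[\theta\circ\sigma]$ for a nonzero homomorphism $\theta:Z\to\Z$. If it becomes divisible by $j$ on a finite cover, then $j$ divides every element of $\theta(mZ)$, by the argument of Lemma~\ref{lem:vanish}.

(3) Every finite-index subgroup of $\tG/2mZ$ contains the nontrivial finite group $mZ/2mZ$.
\end{proof}

\section{Matrix stability}\label{sec:6}

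The notation of this section is independent of Sections~\ref{sec:3}--\ref{sec:5}. Let $G$, $\G$, $\rho$ and $\ep$ be as in Theorem~\ref{thm:ulam}. We write $C$ for constants depending only on $G$ and $\G$, and we assume $\ep$ small in terms of them.

As in \cite{BM,GLMR}, we induce to $G$ and use the Mautner phenomenon. We correct the induced map on solvable subgroups and show that the remaining defect is central. Then \eqref{eq:malcev} removes it.

\begin{notation}
Let $\mathcal F\subset G$ be a Borel fundamental domain for $X=G/\G$. Define $t(g)\in\G$ by $g\in\mathcal Ft(g)$, and let $\beta(g,h\G)=t(gh)t(h)^{-1}$. Put $M=L^\infty(X,M_d(\C))$.

The group $\mathcal G=U(M)\rtimes G$ acts on $\mathcal H=L^2(X,\C^d)$. We say that $(w,g)\in\mathcal G$ \emph{lies over} $g$. The distance between $(w,g)$ and $(w',g)$ is $\|w-w'\|$. Define $T_g\in\mathcal G$ over $g$ by
\[
(T_g\xi)(gx)=\rho(\beta(g,x))\xi(x).
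\]
Then $\|T_gT_h-T_{gh}\|\leq\ep$. Moreover $T_g\to1$ strongly as $g\to1$, since the measure of $\mathcal F\setminus g^{-1}\mathcal F$ tends to zero.

A \emph{lift} of a subgroup $H\subset G$ is a homomorphism $V:H\to\mathcal G$ with $V_h$ over $h$. Distances between maps on $H$ are uniform distances.
\end{notation}

The first two parts of the next lemma are due in substance to Kazhdan \cite{Kazhdan}, see also \cite{Shtern,BOT}. The third uses an argument of de Leeuw and Glicksberg \cite{dLG}.

\begin{lemma}\label{lem:K}
Let $H\subset G$ be a solvable subgroup.
\begin{itemize}
\item[(1)] $H$ has a lift within $3\ep$ of $T$.
\item[(2)] Two lifts of $H$ at distance $\delta\leq1/2$ are conjugate by some $w\in U(M)$ with $\|w-1\|\leq2\delta$.
\item[(3)] A lift of $H$ within $1/4$ of $T$ is strongly continuous.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\mu$ be a left invariant mean on the discrete group $H$. Averages are taken in the weak$^*$ topology of $M$.

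(1) Write $T_{gh}T_h^{-1}=T_g+R(g,h)$, so that $\|R(g,h)\|\leq\ep$, and put $T'_g=\int T_{gh}T_h^{-1}\,d\mu(h)$. Expand
\[
T_{gg'h}T_h^{-1}=(T_g+R(g,g'h))(T_{g'}+R(g',h))
\]
and average over $h$. This gives $\|T'_{gg'}-T'_gT'_{g'}\|\leq2\ep^2$. In the same way $\|1-T_g'^*T'_g\|\leq2\ep^2$. So the unitary parts of the $T'_g$ have defect at most $8\ep^2$ and are within $\ep+2\ep^2$ of $T$. For $\ep\leq1/16$, iteration converges to the required lift.

(2) For lifts $V$ and $V'$, the element $\int V'_hV_h^{-1}\,d\mu(h)\in M$ intertwines them and is within $\delta$ of $1$. Take its unitary part.

(3) Let $\xi\in\mathcal H$. For a neighborhood $O$ of $1$ in $H$, let $\eta_O$ be the vector of least norm in the closed convex hull of $V(O)\xi$. As $O$ shrinks, $\|\eta_O\|$ increases and $\eta_O$ converges to some $\eta$, with $\|\eta-\xi\|\leq\|\xi\|/4$.

If $O'O'\subset O$ and $h\in O'$, then $V_h\eta_{O'}$ lies in the hull for $O$. Therefore $\|V_h\eta_{O'}-\eta_O\|^2\leq\|\eta\|^2-\|\eta_O\|^2$. It follows that $V_h\eta\to\eta$ as $h\to1$. So every $\xi$ is within $\|\xi\|/4$ of the closed subspace of continuous vectors, and this subspace must be $\mathcal H$.
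\end{proof}

We recall some structure theory from \cite[Chapters VI, VII]{Knapp}. Let $A=\exp\mathfrak a$ be the split factor of an Iwasawa decomposition, and let $N$ be its normalizer in $G$. For each nondivisible restricted root $\alpha$, let $U_\alpha=\exp(\mathfrak g_\alpha+\mathfrak g_{2\alpha})$ and $A_\alpha=\exp(\ker\alpha)$. Let $U^+$ be generated by the positive root groups. We use the following facts.
\begin{itemize}
\item[(a)] $N\cap U^+=\{1\}$. For simple $\alpha$ we have $U^+=R_\alpha U_\alpha$, where $R_\alpha$ is generated by the other positive root groups. The reflection in $\alpha$ permutes those groups.
\item[(b)] $A_\alpha$ centralizes $U_{\pm\alpha}$, and $U_{-\alpha}\setminus\{1\}\subset U_\alpha NU_\alpha$.
\item[(c)] Every element of $G$ is a product of a bounded number of elements of root groups.
\end{itemize}
For (c), note that the root groups generate $G$, so by Baire's theorem the claim holds on compact sets. It holds on $A$ by a computation in $SL_2(\R)$. The Cartan decomposition gives the general case.

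Fix a lift $V$ of $A$ within $3\ep$ of $T$. Let $B$ and $B_\alpha$ be the commutants in $M$ of $V(A)$ and $V(A_\alpha)$.

\begin{lemma}\label{lem:roots}
Let $U$ be $U^+$ or a root group. Then $V$ has a unique extension to a lift of $AU$ within $1/4$ of $T$. This extension is within $C\ep$ of $T$, and $V(U)$ commutes with $B$. Moreover, $B$ is finite-dimensional and $B_\alpha=B$ for all $\alpha$.
\end{lemma}
\begin{proof}
An extension within $C\ep$ exists by Lemma~\ref{lem:K}(1) and (2).

The group $A_\alpha$ is noncompact, since the rank is at least two. It therefore acts ergodically on $X$, by Moore's theorem \cite[Theorem 2.2.6]{Zimmer}. For $b,b'\in B_\alpha$, the function $\mathrm{tr}(b^*b')$ is $A_\alpha$-invariant, hence constant. Thus $\dim B_\alpha\leq d^2$. So $B_\alpha$ is spanned by elements $b$ with $V_abV_a^{-1}=\chi(a)b$ for a unitary character $\chi$ of $A$.

Consider any extension within $1/4$ of $T$, and choose $a\in A$ that contracts $U$. For such $b$ and for $u\in U$, Lemma~\ref{lem:K}(3) gives
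\[
\|V_ubV_u^{-1}-b\|_2=\|V_{a^jua^{-j}}\,b\,V_{a^jua^{-j}}^{-1}-b\|_2\longrightarrow0.
\]
So $V(U)$ commutes with $B_\alpha\supset B$. By Lemma~\ref{lem:K}(2), two such extensions are conjugate by a unitary that commutes with $V(A)$. That unitary lies in $B$, so the extensions are equal.

Finally, by (c) each $V_a$ is within $C\ep$ of a product of elements $V_u$. Hence $|\chi(a)-1|\leq C\ep$ for all $a\in A$, which forces $\chi=1$. Thus $B_\alpha=B$.
\end{proof}

By uniqueness, the lift of $U^+$ extends those of the positive root groups. The next proof follows Steinberg's argument for the Bruhat decomposition \cite{Steinberg}.

\begin{proposition}\label{prop:central}
Let $\widehat G\subset\mathcal G$ be generated by $V(A)$ and all the $V(U_\alpha)$. Every element of $\widehat G$ that lies over $1$ belongs to the center of $B$.
\end{proposition}
\begin{proof}
The group $\widehat G$ commutes with $B$, so it suffices to show that such an element lies in $B$.

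Let $\widehat N$ be the group of all $x\in\mathcal G$ that lie over some $n\in N$ and satisfy $xV_ax^{-1}=V_{nan^{-1}}$ for $a\in A$. Its elements over $1$ form $U(B)$. Apply Lemma~\ref{lem:K}(2) to $V$ and the lift $a\mapsto T_nV_{n^{-1}an}T_n^{-1}$. This shows that over each $n\in N$ there is $x\in\widehat N$ within $C\ep$ of $T_n$. For this $x$, the uniqueness in Lemma~\ref{lem:roots} gives
\begin{equation}\label{eq:conj}
xV_ux^{-1}=V_{nun^{-1}},\qquad u\in U_\alpha.
\end{equation}
Since $B$ commutes with $V_u$, equation \eqref{eq:conj} holds for every $x\in\widehat N$ over $n$.

Let $1\neq u\in U_{-\alpha}$, and write $u=u_1nu_2$ as in (b). The element $V_{u_1}^{-1}V_uV_{u_2}^{-1}$ lies over $n$ and commutes with $V(A_\alpha)$. Any element of $\widehat N$ over $n$ does the same, since $n$ centralizes $A_\alpha$. Their ratio lies in $U(B_\alpha)=U(B)$. Hence
\begin{equation}\label{eq:rankone}
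V_u\in V(U_\alpha)\,\widehat N\,V(U_\alpha).
\end{equation}

Put $\Omega=V(U^+)\,\widehat N\,V(U^+)$. Let $\alpha$ be simple, let $u\in U_{-\alpha}$, and let $y\in\widehat N$ have image $w$ in the Weyl group. Then $V_uy\in\Omega$. If $w^{-1}\alpha<0$, this follows from \eqref{eq:conj}. If $w^{-1}\alpha>0$, it follows from \eqref{eq:rankone} and \eqref{eq:conj}.

By (a) and \eqref{eq:conj}, we deduce that $x\Omega\subset\Omega$ whenever $x\in\widehat N$ has a simple reflection as its image. The same is clear when the image is trivial. So $\Omega$ is stable under left multiplication by $\widehat N$ and $V(U^+)$, and hence contains $\widehat G$.

If $V_uyV_{u'}\in\Omega$ lies over $1$, then $y$ lies over an element of $N\cap U^+=\{1\}$. Thus $y\in U(B)$ and $uu'=1$, so $V_uyV_{u'}=y\in B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ulam}]
Choose the factorization in (c) as a Borel function of $g$, and let $W_g\in\widehat G$ be the corresponding product of elements $V_u$. For each minimal central projection $e$ of $B$, Proposition~\ref{prop:central} shows that $g\mapsto W_ge$ is a Borel projective representation of $G$ on $e\mathcal H$.

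Projective representations of a simply connected semisimple Lie group lift to unitary representations \cite{Bargmann}. So there is a strongly continuous homomorphism $\widetilde V:\widetilde G\to\mathcal G$ whose value at any point over $g$ is $W_g$ times a central unitary of $B$.

The groups $AU_\alpha$ lift canonically to $\widetilde G$. On $U_\alpha$, the ratio $\widetilde V_uV_u^{-1}$ is a continuous homomorphism into the center of $B$. It is invariant under conjugation by $A$, so it is trivial. Thus $\widetilde V=V$ on all root groups.

The representation $\widetilde V$ and the algebra $L^\infty(X)$ form a system of imprimitivity of multiplicity $d$ over $X=\widetilde G/\tG$. By Mackey's theorem, $\widetilde V$ is induced from a $d$-dimensional representation of $\tG$. By \eqref{eq:malcev}, it is trivial on $mZ$.

Fix finitely many generators $z$ of $Z$, and write each as a product of elements of root groups in $\widetilde G$. Then $\|\widetilde V_z-1\|\leq C\ep$ and $\widetilde V_z^m=1$. For small $\ep$ this forces $\widetilde V_z=1$. So $\widetilde V$ descends to a continuous lift of $G$, and by (c) this lift is within $C\ep$ of $T$.

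It remains to return to $\G$. Write $(\widetilde V_g\xi)(gx)=c(g,x)\xi(x)$ with $c:G\times X\to U(d)$ Borel, and put $F(g,h)=c(gh^{-1},h\G)$. Then $F(g\gamma,h\gamma)=F(g,h)$ for $\gamma\in\G$. For almost all $g,h,l\in G$ we have
\[
F(g,h)F(h,l)=F(g,l),\qquad\|F(g,l)-\rho(t(g)t(l)^{-1})\|\leq C\ep.
\]
Fix $l\in\mathcal F$ for which these hold for almost all $g$ and $h$, and set $f(g)=F(g,l)$. Then $F(g,h)=f(g)f(h)^{-1}$ almost everywhere. Hence $f(g)^{-1}f(g\gamma)$ is almost everywhere equal to a constant $\pi(\gamma)$, and $\pi$ is a homomorphism.

For almost every $g\in\mathcal F$ we have $\|f(g)-1\|\leq C\ep$ and $\|f(g\gamma)-\rho(\gamma)\|\leq C\ep$. Therefore $\|\pi(\gamma)-\rho(\gamma)\|\leq2C\ep$ for all $\gamma\in\G$.
\end{proof}

\end{document}
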